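\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\G{\Gamma}
\def\La{\Lambda}
\def\g{\gamma}
\def\s{\sigma}
\def\e{\varepsilon}
\def\St{\operatorname{St}}
\def\ssm{\smallsetminus}
\def\<{\langle}
\def\>{\rangle}
\def\step#1{\smallskip\noindent{\em #1}}

\begin{document}
\title[Virtually bicombable groups]
{The conjugacy and isomorphism problems\\ for virtually bicombable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A bicombable group can have index $6$ in a group whose conjugacy problem is unsolvable. For groups of finite cohomological dimension that have a bicombing of linear length, the conjugacy problem remains solvable in all extensions by $\Z/m$ if and only if $m$ is a prime power. The isomorphism problem is unsolvable among the finite extensions of a single bicombable group.
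\end{abstract}

\maketitle

\centerline{\large Introduction}
\smallskip

One argument solves the conjugacy problem in CAT$(0)$ groups, in biautomatic groups and in the other semihyperbolic groups \cite{AB}, \cite{Sh}. It rests on the following property, which they all share. A group $H$, with word metric $d$, is {\em linearly bicombable} if there are a constant $k$ and an $H$-equivariant family of maps $\g_{ab}:[0,\infty)\to H$ such that $\g_{ab}(0)=a$, $\g_{ab}(t)=b$ for $t\ge k\,d(a,b)$, and
$$
d(\g_{ab}(t),\g_{a'b'}(t'))\le k\big(1+d(a,a')+d(b,b')+|t-t'|\big).
$$

In a {\em combable} group one has only the paths that issue from the identity, and no bound on their length. Bridson \cite{B} proved that the conjugacy and isomorphism problems are unsolvable for combable groups; his examples have cubic Dehn functions. Olshanskii and Sapir \cite{OS} later found a group with a quadratic Dehn function and unsolvable conjugacy problem. The conjugacy problem for automatic groups is still open \cite{BRS}.

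The combable groups that lie closest to the linearly bicombable ones are the finite extensions of the latter. They have the same large-scale geometry, and in particular they satisfy a quadratic isoperimetric inequality. All that is lost is the invariance of the paths under finitely many cosets. For general finitely presented groups, Collins and Miller \cite{CM} showed that an extension of index $2$ can destroy the solvability of the conjugacy problem. In the presence of a bicombing, we shall see that the outcome depends on the prime factorization of the index.

\begin{thmA}\label{thmA}
If $m>1$ is not a prime power, then there is a linearly bicombable group $H$ of finite cohomological dimension, and a split extension $H\rtimes\Z/m$, such that no algorithm decides which elements of order $m$ in the extension are conjugate.
\end{thmA}

\begin{thmA}\label{thmB}
Let $H$ be a {\rm CAT}$(0)$ group, or a linearly bicombable group of finite virtual cohomological dimension. Suppose that $H$ is a normal subgroup of finite index in $\G$ and that every element of $\G/H$ has prime-power order. Then $\G$ has a solvable conjugacy problem.
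\end{thmA}

Theorem \ref{thmA} strengthens the first of Bridson's theorems. His second theorem can also be strengthened, so as to hold within one commensurability class.

\begin{thmA}\label{thmC}
There are a linearly bicombable group $H'$, a finite cyclic group $C$, and a recursive sequence of finite presentations of extensions $1\to H'\to\G_n\to C\to1$, such that no algorithm decides which $\G_n$ are isomorphic to $\G_1$.
\end{thmA}

The groups $H$ are built from the kernels of Bestvina and Brady \cite{BB}. Leary and Nucinkis \cite{LN}, and Leary \cite{Le}, used finite groups acting without fixed points on contractible complexes to make finite extensions of such groups with infinitely many conjugacy classes of finite subgroups. We modify their construction so that the classes correspond to the orbits of a linear group; compare \cite{BMV}. Most of the work lies in constructing the bicombing. Theorem \ref{thmB} is proved by an effective form of Smith theory.

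These results do not settle the conjugacy problem for automatic groups. We do not know whether the groups in Theorem \ref{thmA} are automatic, nor whether their combing lines can be chosen to be quasi-geodesics.

\section{Orbits and Fixed Points}

The undecidability in Theorems \ref{thmA} and \ref{thmC} comes from the following form of Mihailova's theorem \cite{Mi}.

\begin{lemma}\label{orbit}
There are a finitely generated free group $F$, a linear action of $F$ on $V=\Z^8$, and a vector $h_0\in V$, such that no algorithm decides which vectors lie in the orbit of $h_0$.
\end{lemma}

\begin{proof}
The group ${\rm SL}_2(\Z)^2$ contains a direct product of two non-abelian free groups, so it has a finitely generated subgroup with unsolvable membership problem. Map $F$ onto this subgroup, let it act on pairs of $2\times2$ integer matrices by left multiplication, and take $h_0=(I,I)$.
\end{proof}

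Let $j$ be the rank of $F$ and put $\La=(F_2\times F_{j+1})\ast F$. We let $\La$ act on $V$ through its retraction onto $F$. The purpose of the first factor is to make the Euler characteristic vanish: the standard presentation of $\La$ is aspherical, with $n=2j+3$ generators and $n-1$ relators.

A simplicial complex is {\em flag-no-square} if it is flag and every $4$-cycle in it has a chord. The next proposition belongs to the circle of ideas in \cite{CF}, \cite{Ol} and \cite{CWY}; Leary \cite{Le} uses similar complexes with $\Z$ in place of $\La$.

\begin{prop}\label{complex}
Let $Q$ be a finite cyclic group whose order $m>1$ is not a prime power. Then $\La\times Q$ acts on a contractible flag-no-square complex $L$ of dimension at most $3$, in such a way that $\La$ acts freely and cocompactly and $Q$ has no fixed point.
\end{prop}

\begin{proof}
Write $Q=C_p\times C_q$ with $p,q>1$ coprime, and put $G=\La\times Q$. Let $K$ be the $Q$-graph with vertex set $Q/C_p\sqcup Q/C_q$ that has a cycle through each of the two orbits and a free orbit of edges joining one orbit to the other. If $P=C_0(K)$, then $C_1(K)\cong P\oplus\Z Q$. The two orbits have coprime sizes, so the augmentation splits and $P=\Z\oplus U$, where $U$ is its kernel.

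The group $C_p$ acts freely off its fixed set, which is connected. It therefore preserves a spanning tree, and $\partial:C_1(K)\to U$ has a $C_p$-equivariant section. The same holds for $C_q$. Summing these sections over cosets and taking an integer combination, we obtain a $Q$-equivariant section. Thus $C_1(K)\cong H_1(K)\oplus U$.

Let $X$ be the union of $K\times\La$ with the product of $K^{(0)}$ and the Cayley graph of $\La$. The $1$-cycles of the Cayley graph form a free $\Z\La$-module of rank $n-1$, so the two splittings give
$$
Z:=H_1(X)\cong\Z\La\otimes\big(H_1(K)\oplus U^n\oplus\Z^{n-1}\big)\cong\Z\La\otimes(P^n\oplus\Z Q).
$$
Hence $Z$ is a finite direct sum of copies of $\Z[G/C_p]$, $\Z[G/C_q]$ and $\Z G$.

Let $z$ be the generator of a summand $\Z[G/C_p]$. The fixed set of $C_p$ in $X$ is connected. Using a $C_p$-invariant spanning tree, we can write $z=z_0+\sum_{g\in C_p}gy$, where $y\in Z$ and $z_0$ is represented by a loop in the fixed set. Attach an orbit $G/C_p\times D^2$ along this loop. Treat the summands $\Z[G/C_q]$ in the same way, and attach a free orbit of discs along the generator of $\Z G$. The boundary map of these $2$-cells is $1-\alpha\beta:Z\to Z$, for some homomorphisms $\beta:Z\to W$ and $\alpha:W\to Z$ with $W$ a finitely generated free $\Z G$-module.

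Since $\La$ is finitely presented, finitely many more free orbits of $2$-cells make the complex simply connected. Let $\eta:W'\to Z$ be their boundary map. The second homology of the resulting complex is the kernel of the surjection $(1-\alpha\beta,\eta):Z\oplus W'\to Z$. The map $(z,w')\mapsto(\beta z,w')$ identifies it with the kernel of
$$
(1-\beta\alpha,\beta\eta):W\oplus W'\to W.
$$
This map is also onto: if $(1-\alpha\beta)z+\eta w'=\alpha w$, then it sends $(\beta z+w,w')$ to $w$. So the second homology is finitely generated and stably free. We make it free by attaching free orbits of $2$-spheres, and kill it with free orbits of $3$-cells.

We now have a contractible $3$-complex on which $G$ acts cocompactly with stabilizers $1$, $C_p$ and $C_q$. By equivariant simplicial approximation we may assume that it is simplicial and that each simplex is fixed pointwise by its stabilizer. Przytycki and \'Swi\c atkowski \cite[Section 2]{PS} give a subdivision of the $3$-simplex, symmetric on the boundary, that turns every simplicial complex of dimension at most $3$ into a flag-no-square complex. Applying it equivariantly gives $L$.
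\end{proof}

\section{Preliminaries on Graph Products}

In this section and the next, $L$ is a contractible flag-no-square complex of dimension at most $3$ on which $\La$ acts freely and cocompactly. Distances are measured in its $1$-skeleton, and $\St(v)$ is the closed star of the vertex $v$. The common neighbours of two distinct non-adjacent vertices span a simplex, if there are any. ``Bounded'' will mean bounded by a constant that depends only on $L$, $V$ and choices made once and for all, and ``near'' will mean at bounded distance from.

The contractibility of $L$ enters the construction through the following lemma. We regard points of $L$ as probability measures on its vertices and use the $\ell^1$ metric.

\begin{lemma}\label{average}
For each $D$ there are $\e>0$ and a $\La$-equivariant Lipschitz map $r$, from the probability measures on $L^{(0)}$ with support of diameter at most $D$ to $L$, with the following properties. The point $r(\nu)$ is near the support of $\nu$, and $r(\nu)\in\St(v)$ whenever $\nu$ has mass at most $\e$ outside $\St(v)$.
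\end{lemma}

\begin{proof}
These measures form a simplicial complex on which $\La$ acts freely and cocompactly. To each simplex assign the intersection of the stars that contain all its vertices, or $L$ if there are none. This subcomplex is contractible: it is a cone if the centres of the stars are pairwise adjacent, and a simplex otherwise. By induction on skeleta there is an equivariant piecewise linear map sending each simplex into its assigned subcomplex. For $\e$ small, precompose it with the map that replaces $\nu$ by the normalization of $(\nu-\e)_+$.
\end{proof}

For an abelian group $V$, let $A(V)$ be the graph product of copies of $V$ over the $1$-skeleton of $L$. We write $n_v$ for the element $n$ of the copy at $v$, and $\chi:A(V)\to V$ for the homomorphism $n_v\mapsto n$. A shortest expression for an element as a product of syllables $n_v$ is unique up to interchanging consecutive syllables whose vertices are adjacent \cite{Gr}. Give the syllables the partial order generated by declaring that each precedes every later one whose vertex is not adjacent to its own. We call this poset, labelled by vertices, a {\em pattern}, and we call its elements {\em letters}. Distances and stars of letters are those of their vertices.

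Two letters {\em overlap} if they are equal or incomparable. If $c<c'$, we write $c\ll c'$ when there is a letter strictly between them, and $c\lessdot c'$ otherwise. Incomparable letters have adjacent vertices, so an antichain has at most four elements. If $c\lessdot c'$, then their vertices are distinct and not adjacent. A {\em cut} is a partition of a pattern into non-empty lower and upper parts, with every lower letter below every upper letter. It is {\em long} if every maximal lower letter is at distance at least $4$ from every minimal upper letter.

\begin{lemma}\label{pattern}
\begin{enumerate}
\item The maximal antichains of a pattern can be listed as $\s_1,\s_2,\dots$ so that each letter occupies an interval of the list, and $\ell<\ell'$ exactly when the interval of $\ell$ ends before that of $\ell'$ begins.
\item Let $c\lessdot c'$, let $z$ be a vertex adjacent to both, and let $w$ be a letter with $z\notin\St(w)$. Then exactly one of $c<w$ and $w<c'$ holds.
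\item If $c\lessdot c'$ and $d(c,c')\ge4$, then the letters above $c$ form the upper part of a cut.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Fishburn's theorem on interval orders \cite{Fi}, it suffices to rule out $a<b$ and $c<d$ with $a\not<d$ and $c\not<b$. In that situation a covering pair in $[a,b]$ and a covering pair in $[c,d]$ would form a $4$-cycle with no chord.

(2) If neither holds, then $w$ is incomparable with $c$ and $c'$, and $c,w,c',z$ is a $4$-cycle with no chord.

(3) Suppose that $b>c$, $e\not>c$ and $e\not<b$. Then $e$ overlaps $c$ and $b$. If $b>c'$ then $e$ overlaps $c'$, and otherwise $b$ overlaps $c'$. In both cases $d(c,c')\le3$.
\end{proof}

We say that $\ell$ is {\em born before} $\ell'$ if its interval begins earlier. In that case every letter below $\ell$ is below $\ell'$.

\begin{definition}
A pattern has {\em moves} of three kinds.
\begin{itemize}
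\item For incomparable $c,e$ there is a {\em slide} $c\to e$, the negative of $e\to c$.
\item For $c\lessdot c'$ with $d(c,c')\le3$ there is a {\em step} $c\to c'$, and there are steps $c\to z$ and $z\to c'$ for each common neighbour $z\in L^{(0)}$. The pair $(c,c')$ is part of the data of each of these steps.
\item For a cut $\ast$ there is an {\em entry} $c\to\ast$ for each maximal lower letter and an {\em exit} $\ast\to c'$ for each minimal upper letter.
\end{itemize}
A sum of moves is {\em small at $\ell$} if it has boundedly many terms, counted with multiplicity, and their letters are all near $\ell$.
\end{definition}

The right-angled Artin group $\La$ is left-orderable, so we can fix a $\La$-invariant total order on $L^{(0)}$ to break ties. Let $\s_1,\s_2,\dots$ be the maximal antichains of a convex subset of a pattern. Let $c_i$ be the first letter of $\s_i\ssm\s_{i+1}$ and $c_i'$ the first letter of $\s_{i+1}\ssm\s_i$, so that $c_i\lessdot c_i'$. Let $Z_i$ be the set of vertices whose star contains $\s_i\cup\s_{i+1}$; it has at most four elements. If it is not empty, let $z_i\in Z_i$ be the vertex that lies in all of $Z_j,\dots,Z_i$ for the least possible $j$.

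The {\em route} of the subset goes from $c_i$ to $c_i'$ by way of $z_i$ if $Z_i\ne\emptyset$, by way of the cut if $d(c_i,c_i')\ge4$, and by the direct step otherwise. It then slides from $c_i'$ to $c_{i+1}$, if these differ. There is one exception: if $z_i=z_{i+1}$, the route stays at that vertex, and the moves $z_i\to c_i'\to c_{i+1}\to z_{i+1}$ are omitted.

For $\ell<\ell'$, let $q(\ell,\ell')=-q(\ell',\ell)$ be the sum of the moves in the route of the interval $[\ell,\ell']$. For incomparable letters let $q(\ell,\ell')$ be the slide, and put $q(\ell,\ell)=0$. {\em Deleting a maximal or minimal letter does not alter the routes between the remaining letters.} (A cut used by such a route is a cut in both patterns, by Lemma \ref{pattern}(3).) The next lemma says that $q$ is nearly a coboundary, as is Mineyev's homological bicombing of a hyperbolic group \cite{Min}.

\begin{lemma}\label{routes}
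In each pattern there are sums of moves $R_\ell$, $D^+_\ell$ and $D^-_\ell$, with $D^\pm_\ell$ small at $\ell$, such that
\begin{enumerate}
\item if $\ell$ overlaps $\ell'$, then $R_{\ell'}-R_\ell$ is small at $\ell$;
\item if $\ell<\ell'$, then $q(\ell,\ell')-(R_{\ell'}-R_\ell)-D_\ell^+-D^-_{\ell'}$ is small at both $\ell$ and $\ell'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a string of consecutive antichains a {\em fan} if some vertex belongs to all of the corresponding sets $Z_j,\dots,Z_{j'}$. In a fan, each $z_i$ lies in $Z_j\cap\dots\cap Z_i$, and it is replaced only when it drops out of this intersection. So the part of a route in a fan is small at each letter of the fan. The antichains that contain a given letter form a fan.

Let $R$ be the route of the whole pattern, with antichains $\s_i$, and let $R_\ell$ be the part of $R$ that precedes the interval of $\ell$. Then (1) is clear. Let $q(\ell,\infty)$ and $q(-\infty,\ell)$ be the routes of the sets of letters $\ge\ell$ and $\le\ell$, and put
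$$
D^+_\ell=q(\ell,\infty)-(R-R_\ell),\qquad D^-_\ell=q(-\infty,\ell)-R_\ell.
$$

Among the letters that overlap $\ell$, let $w$ be one whose interval ends last, at $\s_{i_0}$ say. The maximal antichains of the set of letters $\ge\ell$ are the $\s_i$ with $i>i_0$, preceded by a fan in $\St(w)$. Let $i_1$ be least such that $Z_{i_0+1}\cap\dots\cap Z_{i_1}=\emptyset$. For $i\ge i_1$ the choice of $z_i$ does not depend on the antichains up to $\s_{i_0}$. Note also that a route which crosses a long cut passes through it, and that the part of the route on one side does not depend on the letters on the other side.

Let the {\em forward zone} of $\ell$ run from the birth of $\ell$ to $\s_{i_1+2}$, to the next long cut, or to the end of the pattern, whichever comes first. It is covered by three fans and boundedly many other antichains, and it crosses no long cut. The routes under discussion are therefore small at $\ell$ in this zone. Beyond the zone, $q(\ell,\infty)$ agrees with $R$, and $q(\ell,\ell')$ agrees with $q(-\infty,\ell')$. In particular $D^+_\ell$ is small at $\ell$.

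Similarly, let $\s_{j_0}$ be the first antichain containing a letter that overlaps $\ell'$. Let the {\em backward zone} of $\ell'$ run back from $\ell'$ to $\s_{j_0-2}$, to the previous long cut, or to the start of the pattern, whichever is met first. The routes are small at $\ell'$ in this zone. Before it, $q(-\infty,\ell')$ agrees with $R$, and $q(\ell,\ell')$ agrees with $q(\ell,\infty)$. So $D^-_{\ell'}$ is small at $\ell'$.

The expression in (2) equals $q(\ell,\ell')-q(\ell,\infty)-q(-\infty,\ell')+R$. It vanishes if the forward zone of $\ell$ ends no later than the backward zone of $\ell'$ begins. Otherwise the two zones cover $[\ell,\ell']$, the two letters are near each other, and each of the four terms in (2) is small.
\end{proof}

\section{A Bicombing}

The group $\La$ acts on $A=A(V)$ by $\lambda(n_v)=(\lambda n)_{\lambda v}$, and it preserves $B=\ker\chi$.

\begin{thm}\label{bicombing}
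The group $H=B\rtimes\La$ is finitely generated and linearly bicombable.
\end{thm}

\noindent{\em Scheme of Proof.} To join two elements of $B$, we write out a reduced word for their difference. A prefix $x$ of this word need not lie in $B$, so we correct it by an element with image $\chi(x)$ that is supported on a simplex of $L$. This simplex must lie in the star of whichever letter is being written, and the cost of moving it is proportional to $|\chi(x)|$. In Step 2 we decide how it is to move, in Step 3 when it is to move, and in Step 4 we reconcile its motion with the writing of the letters.

\begin{proof}
\step{Step 1: The setting.} Let $V^+=V\oplus\Z o$, with $\La$ fixing $o$. Let $E$ be the Cayley $2$-complex of $\La$. It is a CAT$(0)$ space, made of products of trees, which we call {\em pieces}, joined by separating edges. At a vertex $\lambda$ of $E$ we give $V^+\otimes\R$ the norm $|n|_\lambda=\|\lambda^{-1}n\|_1$. These norms are constant on each piece, and we interpolate them linearly along the other edges. An equivariant map from $L^{(0)}$ to the vertices of $E$ gives a norm at each vertex of $L$. Norms at nearby points differ by a bounded factor. A vector attached to a letter, a move or a point is always measured in the norm there. Fix also an equivariant Lipschitz map $\xi$ that assigns to each $y\in E$ a probability measure on the vertices of $L$ near $y$.

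Let $Y$ be the graph with vertex set $B\times L^{(0)}$ in which, for each neighbour $u$ of $p$, the vertex $(x,p)$ is joined to $(x,u)$ and to each $(xe_pe_u^{-1},p)$ with $e\in V$ and $|e|_p=1$. The elements $n_un_v^{-1}$ generate $B$, and $L$ is connected, so $Y$ is connected. The group $H$ acts freely and cocompactly on $Y$. It is therefore enough to construct the paths in $Y$, and to do so up to bounded error.

To a pair of vertices $(x_0,p)$ and $(x_1,p')$ we associate the element
$$
o_p\,x_0^{-1}x_1\,o_{p'}^{-1}\in A(V^+).
$$
It has a pattern, whose letters carry weights $n_\ell\in V^+$ with sum zero. We write $|\ell|=|n_\ell|$. Moving one of the two vertices along an edge of $Y$ multiplies this element, on one side, by some $e_ue_{u'}^{-1}$ with $u,u'$ adjacent and $e$ bounded. After adjoining at most two letters of weight zero, we may regard $u$ and $u'$ as two maximal letters or as two minimal letters. We perform the change gradually, adding $\theta e$ to $n_u$ and subtracting it from $n_{u'}$, for $\theta\in[0,1]$.

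The $o$-coordinates of the weights are carried by minimal and maximal letters, unless $o_p$ and $o_{p'}^{-1}$ cancel, in which case all letters lie in $\St(p)$. Hence the sum of the weights below a long cut has $o$-coordinate $1$. It does not depend on $\theta$.

We shall construct a path that is Lipschitz in $\theta$ and is unaffected by deleting a maximal or minimal letter of weight zero.

\step{Step 2: The flow.} For each letter $a$ put $\Phi_a=\sum_\ell n_\ell\,q(\ell,a)$. This is a sum of moves with vector coefficients, and its norm is the sum of the norms of the coefficients. Put
$$
M=\sum_\ell|\ell|,\qquad\rho_a=\Big|\sum_{\ell<a}n_\ell\Big|_a+\Big|\sum_{\ell>a}n_\ell\Big|_a,\qquad\rho=\max_a\rho_a.
$$
Since the weights sum to zero, Lemma \ref{routes} shows that $\Phi_a+\sum_\ell n_\ell R_\ell$ has norm $O(M+\rho_a)$. Therefore
\begin{equation}\label{anchors}
\|\Phi_a-\Phi_b\|=O(M+\rho)\quad\text{for all }a,b.
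\end{equation}
The same lemma shows that $q(u,a)-q(u',a)$ is small at $u$: either the terms $D_a^\pm$ cancel, or $a$ overlaps one of $u,u'$. So each $\Phi_a$ is Lipschitz in $\theta$.

If $a$ overlaps a maximal letter, then all letters that are not below $a$ are near $a$. Arguing likewise for minimal letters, we find a constant $C_1$ such that $\rho_a\le C_1M$ whenever $a$ overlaps a maximal or minimal letter. For all other letters, $\rho_a$ is independent of $\theta$. Let $\omega_s$ be the uniform probability measure on $\{a:\rho_a>s\}$, and define a measure on the letters by
$$
\omega(a)=|a|+\int_{C_1M}^{\max(\rho,\,C_1M)}\omega_s(a)\,ds.
$$
It is Lipschitz in $\theta$ for the $\ell^1$ norm. Its total mass is comparable to $M+\rho$, and it vanishes on maximal and minimal letters of weight zero. Let $\Phi$ be the average of the $\Phi_a$ with respect to $\omega$, or $0$ if $M=0$. By (\ref{anchors}), {\em $\Phi$ is Lipschitz in $\theta$}. It is unaffected by the deletions described in Step 1.

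\step{Step 3: The timetable.} A letter $\ell$ has {\em duration} $|\ell|$, and the duration of a move is the norm of its coefficient in $\Phi$.

Each cut also has a {\em journey}. Let $h$ be the sum of the coefficients of its entries, which equals that of its exits. Let $y,y'\in E$ be the barycentres of the letters of its entries and of its exits, weighted by the durations of those moves. The journey follows the geodesic from $y$ to $y'$ at speed $1/|h|$, the norm being taken at the moving point. It takes no time if $h=0$.

Suppose that the coefficients at the cut change by a small amount $\delta$. Barycentres in a CAT$(0)$ space are $1$-Lipschitz for the transport metric \cite{St}, so $y$ moves by $O(\delta)$ divided by the total duration of the entries. This is $O(\delta/|h|_y)$, and similarly for $y'$. If the cut is long then $h$ is constant. In that case moving $y$ alters the geodesic only until it crosses a separating edge at distance more than $1$ from $y$, and up to that point the norm is comparable to the norm at $y$. If the cut is not long, then the geodesic has bounded length and $h$ changes by $O(\delta)$. In both cases the duration of the journey changes by $O(\delta)$, and the position at a given time changes by $O(\delta/|h|)$. So the list of all durations is Lipschitz in $\theta$ for the $\ell^1$ norm.

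We now define times $s_b\le t_b$ for each letter $b$. The letter $b$ starts at time $t_b$. A slide between $c$ and $e$ starts at $\max(t_c,t_e)$, and a step for the pair $(c,c')$ starts at $t_{c'}$. Each finishes when its duration has elapsed. Let $s_b$ be the least time $\ge0$ by which the following have finished:
\begin{itemize}
\item the letters below $b$;
\item the slides that involve a letter below $b$;
\item the steps for pairs $(c,c')$ with $c\ll b$.
\end{itemize}
If $b$ is a minimal upper letter of a cut, then $s_b$ depends only on the cut. From time $s_b$ we {\em cross the cut}: we perform all its entries simultaneously, then its journey, then all its exits. We let $t_b$ be the time at which this is complete. For other letters, $t_b=s_b$.

Each item listed for $b$ starts at a time $t_e$ with $e$ born before $b$, so the definition is not circular. If $e$ is born before $b$, then everything listed for $e$ is listed for $b$. If, moreover, $e$ is a minimal upper letter of a cut, then some minimal upper letter of that cut lies below $b$. Thus $t_e\le s_b$, even if moves of duration zero are left off the lists. It follows that deleting a maximal or minimal letter of weight zero does not affect the timetable.

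Each time is a maximum of sums of distinct durations, so it is Lipschitz in $\theta$. In particular this holds for the time $T$ at which everything has finished. Hence $T$ is at most a constant times the distance between the two given vertices of $Y$.

Call a letter $w$ {\em current} at time $t$ if $t_w\le t$ and $t<s_b$ for all $b>w$. The current letters form an antichain, and every slide or step in progress involves a current letter. So only boundedly many items are in progress at once. If no letter is current, then a cut is being crossed.

Let $p(t)$ be the vertex of a current letter or, if a long cut is being crossed, a vertex near the position reached on its journey. While any other cut is being crossed, let $p(t)$ be the vertex of a maximal lower letter. (If the pattern is empty, put $p(t)=p$.) Journeys across long cuts have speed at most $1$, and letters that are neither maximal nor minimal have duration at least $1$. So $p(t)$ moves a bounded distance when $t$ or $\theta$ changes by at most $1$.

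\step{Step 4: The state at time $t$.} A letter $w$ may start while some steps for pairs $(c,c')$ with $c\lessdot w$ are unfinished. Let $\delta_w(t)$ be the sum of their remaining durations. There are boundedly many such steps, and they are near $w$, because $c'$ overlaps $w$. Put
$$
k_w(t)=\big(\min(t-t_w,|w|)-\delta_w(t)\big)_+,\qquad
\phi_w(t)=\min\big(\delta_w(t),\,(t-t_w)_+,\,|w|\big).
$$
The {\em written part} of $w$ is the vector of norm $k_w(t)$ in the direction of $n_w$. Before $w$ becomes current we have $k_w=\phi_w=0$. If $t\ge s_b$ for some $b>w$, or if $t\ge T$, then $k_w=|w|$ and $\phi_w=0$. Call $w$ {\em active} if it is current and $\phi_w=\delta_w$. A current letter is active if $k_w>0$ or if it is minimal.

We define a vector $\mu_z(t)$ for each vertex $z$ of $L$ and a vector $\mu_\ast(t)$ for each cut, as follows. Place the written part of each letter at its vertex. Then, for each move, transfer the elapsed fraction of its coefficient from its initial end to its terminal end. The total of these vectors is the sum of the written parts. For a constant $N$ to be chosen, define a measure on $L^{(0)}$ by
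$$
\nu(t)=\sum_z|\mu_z|\,[z]+\sum_\ast|\mu_\ast|\,\xi(y_\ast)+N\sum_w\phi_w\,[w].
$$
Here $[\,\cdot\,]$ is the unit mass at a vertex, and $y_\ast$ is the position reached on the journey across $\ast$. Note that $\mu_\ast=0$ unless $\ast$ is being crossed. By Step 3, the written parts and the measure $\nu$ are Lipschitz in $t$ and $\theta$ for the $\ell^1$ norm.

\smallskip
\noindent{\em Claim. If $w$ is current, then $\mu$ is supported near $w$, and its total norm outside $\St(w)$ is $O(\delta_w)$.}
\smallskip

Fix a vertex $z\notin\St(w)$. Call a letter with vertex $z$ {\em early} if it is below $w$ and {\em late} if it is above $w$, and classify the ends of moves at that letter in the same way. If $z$ occurs as the common neighbour in a step for $(c,c')$, call that end early if $c<w$ and late if $w<c'$. This is a dichotomy by Lemma \ref{pattern}(2).

Suppose that a route reaches $z$ by a step for $(c_i,c_i')$ and leaves it by a step for $(c_j,c_j')$. These two ends have the same type. Indeed $c_j<w<c_i'$ is impossible, while $c_i<w<c_j'$ would put $w$ in one of the antichains from $\s_{i+1}$ to $\s_j$, and hence in $\St(z)$. It follows that the complete contributions of the early letters and early ends to $\mu_z$ sum to zero.

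As $w$ is current, no late letter and no move with a late end has started. All early letters are fully written. All moves with an early end have finished, except for the steps counted by $\delta_w$. So $\mu_z$ is a signed sum of the remaining parts of those steps, and the claim follows.

The same cancellation applies while a cut is being crossed. At such a time everything below the cut has finished and nothing above it has started. So $\mu$ is supported on the cut itself, on its maximal lower and minimal upper letters, and on their neighbours. If the cut is long, every route that crosses it passes through it. The lower letters then hold nothing once the entries are complete, and the upper letters hold nothing until the exits begin.

Thus $\nu(t)$ is always supported near $p(t)$. Let $D$ bound the diameter of its support; this does not depend on $N$. Take $r$ and $\e$ from Lemma \ref{average}. By the claim, we can choose $N$ so that
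\begin{equation}\label{tangent}
\nu\big(L^{(0)}\ssm\St(w)\big)\le\tfrac{\e}{2}\,\|\nu\|\quad\text{whenever $w$ is active.}
\end{equation}

\step{Step 5: The paths.} Round the written parts to lattice vectors, discard their $o$-coordinates, and let $x(t)\in A$ be the product of the resulting syllables in the order of the pattern. At most four letters need rounding, so $h=\chi(x(t))$ has norm $O(\|\nu\|+1)$ at $p(t)$. Let $r_z$ be the barycentric coordinates of $r(\nu/\|\nu\|)$; if $\nu=0$, use the vertex $p(t)$ instead. Choose $m(t)\in A$, supported on the simplex $\{z:r_z>0\}$, such that $\chi(m(t))=h$ and the syllable at each $z$ differs from $r_zh$ by a bounded amount. Define
$$
\g(t)=\big(x_0\,x(t)\,m(t)^{-1},\ p(t)\big)\in Y.
$$
This path starts near $(x_0,p)$, and it is near $(x_1,p')$ for $t\ge T$. Since $H$ acts freely, the choices can be made equivariantly.

It remains to show that $\g(t)$ moves a bounded distance when $t$ changes by at most $1$, or when $\theta$ runs from $0$ to $1$. Let $x,m,\nu$ and $x',m',\nu'$ be the data before and after. If the initial point $x_0$ changes, we keep $x_0$ in the formula and absorb the change into $x'$ as a left factor.

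During the change, the unrounded product traces a path of bounded length in the standard cube complex of the right-angled Artin group $A$. It moves only in the directions of active letters. For a maximal letter $u$, this is because its written part varies only while $k_u>0$. For a minimal letter $u$, it is because the change in $n_u$ cancels the change in $x_0$ once $u$ is fully written. Therefore $x'=xy$, where $y$ is a word of bounded length in the vertex groups of letters that are active at some stage. These letters are near $p(t)$.

If $\|\nu\|$ is below a suitable constant, then $m$ and $m'$ have bounded length. If it is above that constant, then (\ref{tangent}) and the Lipschitz property of $\nu$ show that $m$ and $m'$ are supported in the star of each letter that occurs in $y$, so they commute with $y$. In addition, the coordinates $r_z$ change by $O(1/\|\nu\|)$, so $mm'^{-1}$ has bounded length.

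In both cases $mym'^{-1}$ is an element of $B$ that has bounded length in the vertex groups near $p(t)$. Up to the action of $\La$ there are only finitely many possibilities for this element together with the two values of $p(t)$. So the two points of $Y$ are a bounded distance apart.
\end{proof}

\section{Unsolvable Conjugacy and Isomorphism Problems}

Let $Q=\<g\>$ and $L$ be as in Proposition \ref{complex}. We let $Q$ act trivially on $V$, so that it acts on $A$ by $g(n_v)=n_{gv}$. Put
$$
\G=H\rtimes Q=B\rtimes(\La\times Q)\ \subset\ A\rtimes(\La\times Q).
$$
Fix a vertex $v$. For $h\in V$ define
$$
g_h=h_v\,g\,h_v^{-1}=h_vh_{gv}^{-1}\,g\in\G.
$$
This element has order $m$. A word representing it can be computed from $h$, using a fixed edge path from $v$ to $gv$.

\begin{prop}\label{conj}
The elements $g_h$ and $g_{h'}$ are conjugate in $\G$ if and only if $h'\in\La h$.
\end{prop}

\begin{proof}
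If $g$ fixed a non-trivial element of $A$, it would preserve the simplex spanned by the minimal letters of that element, and so it would fix a point of $L$. Hence the centralizer of $g$ in $A\rtimes(\La\times Q)$ is $\La\times Q$. The elements of $A\rtimes(\La\times Q)$ that conjugate $g_h$ to $g_{h'}$ are therefore those of the form $h'_v\,\lambda g^i\,h_v^{-1}$. Such an element lies in $\G$ exactly when $h'=\lambda h$.
\end{proof}

\subsection*{The Proof of Theorem \ref{thmA}}
By Theorem \ref{bicombing}, $H$ is linearly bicombable. It is a subgroup of $A\rtimes\La$, and both $A$ and $\La$ are right-angled Artin groups of finite dimension, so $H$ has finite cohomological dimension. By Lemma \ref{orbit} and Proposition \ref{conj}, no algorithm decides which $g_h$ are conjugate to $g_{h_0}$ in $\G$.\hfill$\square$

\begin{remark}
There are also torsion-free examples. The preimage of the diagonal under $\G\times\Z\to Q\times Q$ is torsion-free, and it contains the linearly bicombable group $H\times m\Z$ with index $m$. In it, $(g_h,1)$ is conjugate to $(g_{h_0},1)$ if and only if $h\in\La h_0$.
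\end{remark}

\subsection*{The Proof of Theorem \ref{thmC}}
Take $m=6$. The group $\G$ is combable, hence finitely presented. For $h\in V$ put
$$
\G_h=\<\,\G,\,x,\,y\mid x^5,\ y^7,\ [x,g_{h_0}],\ [y,g_h]\,\>.
$$
Thus $\G_h$ is obtained from $\G$ by amalgamating cyclic groups of orders $30$ and $42$ along $\<g_{h_0}\>$ and $\<g_h\>$.

If $g_h$ is conjugate to $g_{h_0}$, then replacing $y$ by a conjugate shows that $\G_h\cong\G_{h_0}$. Conversely, suppose that $\G_h\cong\G_{h_0}$. Then $\G_h$ has subgroups of orders $30$ and $42$ that meet in a subgroup of order $6$. Finite subgroups of $\G$ have order dividing $6$, so these two subgroups are conjugates of the two cyclic factors. Hence $\<g_h\>$ is conjugate to $\<g_{h_0}\>$ in $\G_h$, and therefore in its retract $\G$. As $g_h$ and $g_{h_0}$ have the same image in $Q$, they are conjugate. So no algorithm decides which $\G_h$ are isomorphic to $\G_{h_0}$.

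Let $H'$ be the kernel of the evident map from $\G_h$ onto $C=Q\times\Z/5\times\Z/7$. It acts on the Bass--Serre tree with trivial edge stabilizers, and the quotient graph does not depend on $h$. So $H'$ is the free product of $35$ copies of $H$ and a free group whose rank does not depend on $h$.

Finally, a free product of linearly bicombable groups is linearly bicombable. Concatenate the paths for the syllables of the normal form, allowing time exactly $kl$ for a syllable of length $l$. Moving an endpoint to a neighbour affects only the first or the last syllable.\hfill$\square$

\section{Solvable Conjugacy Problems}

We now prove Theorem \ref{thmB}. The first lemma is a version of Smith's theorem for sequences of maps. Homology is taken with coefficients in $\mathbb F_p$, where $p$ is a prime.

\begin{lemma}\label{smith}
Let $K_0\to K_1\to\cdots$ be equivariant maps between $\Z/p^j$-CW-complexes of dimension at most $e$, each inducing zero on reduced homology. Then the composite of any $(e+2)^j$ consecutive maps induces zero on the reduced homology of the fixed sets.
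\end{lemma}

\begin{proof}
Suppose that $j=1$, and consider the Tate homology of $\Z/p$ with coefficients in the augmented chain complex of $K_i$ \cite[VII.10]{Br}. It has a natural filtration with $e+2$ factors, which are subquotients of the Tate homology of the modules $\widetilde H_{-1}(K_i),\dots,\widetilde H_e(K_i)$. Each map is zero on these factors, so a composite of $e+2$ maps is zero. Since $K_i$ is finite dimensional, the inclusion of its fixed set induces an isomorphism on Tate homology. In each degree, the Tate homology of the fixed set is naturally the direct sum of its reduced homology groups. This proves the case $j=1$. The general case follows by induction, on passing to the fixed sets of the subgroup of order $p$.
\end{proof}

The second lemma is an effective form of a standard fact about translation numbers \cite{AB}, \cite[III.$\G$.4]{BH}. Recall that combable groups have solvable word problem.

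\begin{lemma}\label{translation}
Let $H$ be linearly bicombable. Given $c\in H$, one can compute its order and, if this is infinite, a number $\e>0$ such that $d(1,c^i)\ge\e|i|$ for all $i$.
\end{lemma}

\begin{proof}
Let $S\subset H$ be finite and let $x$ lie in its centralizer $Z(S)$. For $s\in S$ we have $s\g_{1,x}=\g_{s,xs}$. So at each point $z$ of $\g_{1,x}$, the elements $z^{-1}sz$ have length at most $k(1+2d(1,s))$. These elements determine the coset $Z(S)z$. It follows that $\g_{1,x}$ stays within a computable distance of $Z(S)$.

Projecting the paths to $Z(S)$, we obtain a computable finite generating set in which $x$ has length at most $k\,d(1,x)+1$. Projecting the ladders between neighbouring paths, we see that the relations up to a computable length present $Z(S)$.

Apply this first to $\{c\}$, and then to a generating set $S$ of $Z(c)$. The group $Z(S)$ is abelian and contains $c$. From its presentation we can compute the order of $c$ and, if this is infinite, a homomorphism $Z(S)\to\Z$ that does not kill $c$. Together with the linear bound on lengths, this gives $\e$.
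\end{proof}

Let $H$ and $\G$ be as in Theorem \ref{thmB}, and fix a word metric on $\G$. The dimension hypothesis is used only in the following lemma. We write $\Delta$ for the simplex with vertex set $\G$, and $\Delta_s$ for the Rips complex formed by the faces of diameter at most $s$.

\begin{lemma}\label{dimension}
There is an integer $e$ with the following property. Given $s$, one can compute $s'$ for which there is a continuous map from $\Delta_s$ to the $e$-skeleton of $\Delta$, sending each face $\s$ into the span of the vertices within distance $s'$ of $\s$.
\end{lemma}

\begin{proof}
Suppose that a subgroup $H_0$ of finite index acts freely on a contractible complex $X$ of dimension $e$. Compose $H_0$-equivariant cellular maps $\Delta_s\to X\to\Delta$. We may take the composite to be simplicial on an iterated barycentric subdivision. Such a map is described by finitely many data, so one can be found by search, and $s'$ can be read off.

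Suppose instead that $H$ acts geometrically on a CAT$(0)$ space $X$. Map $\G$ to an orbit by an $H$-equivariant map, and extend to $\Delta_s$ by taking barycentres. Then map $X$ to $\Delta$ by a partition of unity subordinate to a cover by balls of fixed radius about the orbit points. This cover has bounded multiplicity, and $s'$ is linear in $s$.
\end{proof}

\begin{prop}\label{chains}
Given $g\in\G$ and $n\ge d(1,g)$, one can compute $D$ with the following property. If $d(x,gx)\le n$, then there is a sequence $1=x_0,x_1,\dots,x_l\in\<g\>x$ in which $d(x_i,x_{i+1})\le D$ and $d(x_i,gx_i)\le D$ for all $i$.
\end{prop}

\begin{proof}
Let $q=p^j$ be the order of $g$ in $\G/H$ and put $c=g^q\in H$. For $s\ge qn$ let
$$
Z_s=\{y\in\G: d(y,cy)\le s\}.
$$
Let $P_s$ be the complex whose simplices are the subsets of diameter at most $s$ in $\<c\>\backslash Z_s$. Left multiplication by $g$ defines an action of $\Z/q$ on $P_s$.

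Suppose that $c$ has infinite order, and take $\e$ from Lemma \ref{translation}, adjusted to the metric of $\G$. The function $f(y)=\inf_i\,(i+d(y,c^i)/\e)$ is finite and $1/\e$-Lipschitz, and $f(cy)=f(y)+1$. Represent each orbit of $\<c\>$ by its point with $0\le f<1$. If $y,y'\in Z_s$ are such representatives and $d(y,c^iy')\le s$, then $|i|\le1+s/\e$, so $d(y,y')\le s(2+s/\e)$. If $c$ has finite order, any representatives satisfy a similar bound. Thus $P_s$ lifts simplicially to a Rips complex of $\G$ whose parameter is computable.

This has two consequences. First, move each representative a bounded distance into $H$, and then move it back along its combing line towards $1$. By equivariance, $c$ displaces the points of these lines by a computably bounded amount. On any finite subcomplex of $P_s$ this gives a sequence of contiguous maps ending in a constant. So we can compute $s'$ such that $P_s\to P_{s'}$ is zero on reduced homology. Secondly, Lemma \ref{dimension} gives a map $\psi$, from $P_s$ to the $e$-skeleton of some later $P_{s'}$, that moves points by a computably bounded amount.

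The map $\psi$ need not commute with $g$. We remedy this with the product construction from Serre's theorem on cohomological dimension \cite[VIII.3]{Br}. Let $N_s\subset(P_s)^q$ be the set of tuples that lie in a common simplex. Let $K_s\subset N_s$ consist of the tuples whose entries lie in the $e$-skeleton. The group $\Z/q$ acts on both by
$$
g\cdot(y_0,\dots,y_{q-1})=(gy_{q-1},gy_0,\dots,gy_{q-2}).
$$
The space $N_s$ deformation retracts, non-equivariantly, onto the diagonal copy of $P_s$. The formula $(y_i)\mapsto(g^i\psi g^{-i}y_i)$ is equivariant. So we can compute $s'$ and $s''$ for which there are equivariant maps
$$
K_s\subset N_s\subset N_{s'}\longrightarrow K_{s''}.
$$
The composite is zero on reduced homology, and it moves points by a computably bounded amount. Each $K_s$ has dimension at most $qe$.

Start with $s=qn$ and repeat this $(qe+2)^j$ times. The elements $y=1$ and $y=x$ give fixed points $(y,gy,\dots,g^{q-1}y)$ of $K_{qn}$. By Lemma \ref{smith}, their images are joined by a path of fixed points in $K_s$, for a computable $s$. Follow the first coordinate along this path, choose nearby vertices, and lift them to $\G$. After increasing $s$ computably, we obtain a sequence in $Z_s$ from $1$ to $\<c\>x$, with consecutive terms at most $s$ apart, each term $y$ of which satisfies $d(gy,c^iy)\le s$ for some $i$.

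It remains to bound $i$. If $c$ has finite order there is nothing to do. Otherwise, $(c^{-i}g)^q=c^{1-qi}$ displaces $y$ by at most $qs$, so $\e|1-qi|\le qs$. Hence $d(y,gy)\le s+|i|s$ is computably bounded.
\end{proof}

\subsection*{The Proof of Theorem \ref{thmB}}
Given $g,g'\in\G$ of length at most $n$, compute $D$ as in Proposition \ref{chains}. Form the finite graph whose vertices are the elements of length at most $D$, two being adjacent if they are conjugate by an element of length at most $D$. This graph can be constructed because $\G$ has solvable word problem. If $g'=x^{-1}gx$, then $d(x,gx)\le n$, and the elements $x_i^{-1}gx_i$ form a path from $g$ to $g'$. So $g$ and $g'$ are conjugate if and only if they lie in the same component of the graph.\hfill$\square$

\begin{remark}
Automaticity passes to finite extensions \cite{E}. So if one of the groups $H$ of Theorem \ref{thmA} is automatic, then there is an automatic group with unsolvable conjugacy problem. The construction in Section 3 does not provide a regular language, since it depends on the numerical values of the weights. Theorem \ref{thmB} shows that no such example can be found among the extensions of biautomatic groups of finite dimension by finite $p$-groups.
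\end{remark}

\begin{thebibliography}{99}

\bibitem{AB} J.M. Alonso and M.R. Bridson, {\em Semihyperbolic groups}, Proc. London Math. Soc. {\bf 70} (1995), 56--114.

\bibitem{BB} M. Bestvina and N. Brady, {\em Morse theory and finiteness properties of groups}, Invent. Math. {\bf 129} (1997), 445--470.

\bibitem{BMV} O. Bogopolski, A. Martino and E. Ventura, {\em Orbit decidability and the conjugacy problem for some extensions of groups}, Trans. Amer. Math. Soc. {\bf 362} (2010), 2003--2036.

\bibitem{B} M.R. Bridson, {\em The conjugacy and isomorphism problems for combable groups}, Math. Ann. {\bf 327} (2003), 305--314.

\bibitem{BH} M.R. Bridson and A. Haefliger, {\em Metric Spaces of Non-Positive Curvature}, Springer, 1999.

\bibitem{BRS} M.R. Bridson, T.R. Riley and A.W. Sale, {\em Conjugator length in finitely presented groups}, arXiv:2607.20401.

\bibitem{Br} K.S. Brown, {\em Cohomology of Groups}, Springer, 1982.

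\bibitem{CWY} S. Cappell, S. Weinberger and M. Yan, {\em Fixed point sets and the fundamental group II: Euler characteristics}, Proc. Roy. Soc. Edinburgh Sect. A (2024).

\bibitem{CM} D.J. Collins and C.F. Miller III, {\em The conjugacy problem and subgroups of finite index}, Proc. London Math. Soc. {\bf 34} (1977), 535--556.

\bibitem{CF} P.E. Conner and E.E. Floyd, {\em On the construction of periodic maps without fixed points}, Proc. Amer. Math. Soc. {\bf 10} (1959), 354--360.

\bibitem{E} D.B.A. Epstein, J.W. Cannon, D.F. Holt, S.V.F. Levy, M.S. Paterson and W.P. Thurston, {\em Word Processing in Groups}, Jones and Bartlett, 1992.

\bibitem{Fi} P.C. Fishburn, {\em Interval Orders and Interval Graphs}, Wiley, 1985.

\bibitem{Gr} E.R. Green, {\em Graph products of groups}, Ph.D. thesis, University of Leeds, 1990.

\bibitem{Le} I.J. Leary, {\em On finite subgroups of groups of type VF}, Geom. Topol. {\bf 9} (2005), 1953--1976.

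\bibitem{LN} I.J. Leary and B.E.A. Nucinkis, {\em Some groups of type VF}, Invent. Math. {\bf 151} (2003), 135--165.

\bibitem{Mi} K.A. Mihailova, {\em The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR {\bf 119} (1958), 1103--1105.

\bibitem{Min} I. Mineyev, {\em Straightening and bounded cohomology of hyperbolic groups}, Geom. Funct. Anal. {\bf 11} (2001), 807--839.

\bibitem{Ol} R. Oliver, {\em Fixed-point sets of group actions on finite acyclic complexes}, Comment. Math. Helv. {\bf 50} (1975), 155--177.

\bibitem{OS} A.Yu. Olshanskii and M.V. Sapir, {\em Conjugacy problem in groups with quadratic Dehn function}, Bull. Math. Sci. {\bf 10} (2020); arXiv:1809.00280.

\bibitem{PS} P. Przytycki and J. \'Swi\c atkowski, {\em Flag-no-square triangulations and Gromov boundaries in dimension 3}, Groups Geom. Dyn. {\bf 3} (2009), 453--468.

\bibitem{Sh} H. Short, {\em Groups and combings}, preprint, ENS Lyon, 1990.

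\bibitem{St} K.-T. Sturm, {\em Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. {\bf 338} (2003), 357--390.

\end{thebibliography}

\end{document}
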